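\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hnabla}{\widehat{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[A converse to the positive mass theorem]
{A converse to the positive mass theorem for asymptotically hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

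\begin{abstract}
In this article, we ask which asymptotically hyperbolic ends occur on complete manifolds with scalar curvature at least $-n(n-1)$. In dimension $n\geq 4$ the positive mass theorem turns out to be the only obstruction. Every end with future timelike mass vector is exactly the end of a complete metric on $\bR^n$, which has constant scalar curvature if the end does. In dimension three this is false, because the mass bounds every moment of the mass aspect function. We give a Lorentz invariant condition under which a three-dimensional end can be filled, and deduce that the order of this bound is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A metric with scalar curvature $R=-n(n-1)$ is a time-symmetric vacuum initial data set for the Einstein equations with negative cosmological constant. The inequality $R\geq -n(n-1)$ allows matter of non-negative energy. When such a metric approaches the hyperbolic metric at infinity, its end has a \emph{mass vector} $p\in\bR^{n,1}$. The positive mass theorem of Wang~\cite{Wang} and Chru\'sciel--Herzlich~\cite{CH} states that on a complete spin manifold $p$ is future timelike, unless the manifold is hyperbolic space. For the removal of the spin assumption, see~\cite{CD19,HJM,HKLZ}. Without completeness any vector can occur~\cite{Cortier}.

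An end carries much more information than $p$. Cortier, Dahl and Gicquaud~\cite{CDG} classified the Lorentz equivariant linear functionals of the leading term of the metric with values in finite-dimensional representations. They found two infinite families of \emph{linear masses}, of which $p$ is a single member. There are also the later terms of the expansion, and nonlinear functions of all of these. Is any such quantity subject to a positivity theorem of its own? All questions of this kind are contained in one: \emph{which ends can be filled in?}

Earlier work deforms a given end into a special one. Andersson, Cai and Galloway~\cite{ACG} did so when the mass aspect function has a sign. For $n\geq4$, Chru\'sciel, Galloway, Nguyen and Paetz~\cite{CGNP} made the mass aspect affine while increasing the scalar curvature and almost preserving $p$. They were unable to treat $n=3$. Vacuum gluings to Kottler ends, under smallness or decay assumptions, are due to Chru\'sciel and Delay~\cite{CD09}; see also~\cite{CCN,Martinian}. In the asymptotically flat case, Czimek and Rodnianski~\cite{CR} discovered that the nonlinearity of the constraints turns the linear obstructions to gluing into inequalities; see also Mao, Oh and Tao~\cite{MOT}. Here we prescribe the whole end, with no smallness assumption, and construct the interior.

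\subsection{Statement of results}

We write the hyperbolic metric as $b=ds^2+r^2\sigma$, where $r=\sinh s$ and $\sigma$ is the round metric on $\bS^{n-1}$. An \emph{end} is a metric near infinity with $R\geq-n(n-1)$ which approaches $b$ at a rate $r^{-\tau}$, $\tau>n/2$; see Definition~\ref{defEnd}. A metric is \emph{vacuum} if $R=-n(n-1)$. A \emph{filling} of an end is a complete connected spin manifold without boundary, with $R\geq -n(n-1)$, which outside a compact set is isometric to a neighborhood of infinity in that end.

Our first main result is the converse of the positive mass theorem.

\begin{theorem}\label{thmHigh}
Let $n\geq4$, and let $g$ be an end which is not isometric near infinity to the end of $\bH^n$. Then $g$ has a filling if and only if $p(g)$ is future timelike.

In that case the filling can be chosen on $\bR^n$, arbitrarily close to $b$ in the uniform norm, equal to $b$ on an arbitrarily large ball, and with no closed minimal hypersurface. If $g$ is vacuum, the filling can also be chosen vacuum.
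\end{theorem}

So for $n\geq4$ there is no other positivity theorem at infinity. A property shared by the ends of all complete vacuum metrics on $\bR^n$ holds for every vacuum end with future timelike mass vector, whether or not it is linear or depends on a finite jet.

Dimension three is different. There an end has a mass aspect function $\mu\in C^\infty(\bS^2)$, and $p=\int(1,x)\mu\,d\sigma$. For a non-zero positive measure $N$ on $\bS^2$ we set
\begin{equation}\label{eqPoisson}
 V_N(s,x)=\frac1{4\pi}\int_{\bS^2}(\cosh s-\sinh s\; x\cdot\theta)^{-3}\,dN(\theta).
\end{equation}
This is the positive solution of $\Delta V=3V$ on $\bH^3$ with boundary value $N$. We define
\[
 I(N)=\int_{\bH^3}\frac{|\nabla^2V_N-V_Nb|^2}{V_N}\,d\mu^b\in[0,\infty].
\]
The functional $I$ is convex and Lorentz invariant. It vanishes exactly when $N$ has an affine density, that is, on the weights which define $p$.

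\begin{theorem}\label{thmThree}
There are universal constants $c,C>0$ with the following properties. Let $g$ be a three-dimensional end with mass aspect $\mu$, and let $E=\int\mu\,d\sigma$.
\begin{enumerate}
\item If $g$ has a filling, then $E\geq0$, and for every $\varphi\in C^\infty(\bS^2)$,
\[
 \Big|\int_{\bS^2}\varphi\mu\,d\sigma\Big|\leq C\|\varphi\|_{C^3}\big(\sqrt E+E\big).
\]
\item If $\int\mu\,dN+c\,I(N)>0$ for every non-zero positive measure $N$, then $g$ has a filling on $\bR^3$. If $g$ is vacuum, the filling can be chosen vacuum.
\item The hypothesis of \textup{(2)} holds if $\mu=\bar\mu+\mu'$, where $\bar\mu$ is a positive constant, $\mu'$ is orthogonal to the affine functions, and
\[
 \|\mu'\|_{H^{-3/2}}\leq c\min(\sqrt{\bar\mu},1).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corThree}
Let $\mu_1\neq0$ be a smooth function on $\bS^2$, orthogonal to the affine functions. There are constants $0<c_1<c_2$ such that, for small $\epsilon>0$, an end with mass aspect $\bar\mu+\epsilon\mu_1$ has a filling if $\bar\mu\geq c_2\epsilon^2$, and has none if $\bar\mu\leq c_1\epsilon^2$. Moreover, there are three-dimensional vacuum ends with future timelike mass vector and no filling.
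\end{corollary}

The norms in (1) and (3) differ. Thus for $n=3$ we find the order of the threshold, but not a complete characterization. We expect (1) to hold with $\|\varphi\|_{H^{3/2}}$, but we have not proved this.

The existence statements rest on the following gluing theorem.

\begin{theorem}\label{thmGluing}
Let $g_1$ and $g_2$ be ends. If $n\geq4$, assume that $p(g_2)-p(g_1)$ is future timelike. If $n=3$, assume that $\mu(g_2)>\mu(g_1)$ pointwise. Then for all large $s_1$ there is a metric $g$ with $R\geq-n(n-1)$ which equals $g_1$ for $s\leq s_1$ and equals $g_2$ near infinity. If $g_1$ and $g_2$ are vacuum, $g$ can be chosen vacuum. In the region $s\geq s_1$ the coordinate spheres are strictly mean convex, and $\sup|g-b|_b$ tends to zero as $s_1\to\infty$.
\end{theorem}

\subsection{Outline of the paper}

In Section~\ref{secPrelim}, we define ends and their mass. In Section~\ref{secGluing}, we glue two ends across a shell of matter and then replace the matter by rapid oscillations of the metric. This proves Theorems~\ref{thmGluing} and~\ref{thmHigh}. In Section~\ref{secFilling}, we construct three-dimensional fillings by convex duality. In Section~\ref{secObstruction}, we obtain the three-dimensional obstructions from a pair of harmonic spinors.

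\section{Preliminaries and basic definitions}\label{secPrelim}

\subsection{Scalar curvature of foliated metrics}

A prime denotes $\partial_s$. For a family $\gamma=\gamma_s$ of metrics on $\bS^{n-1}$, set $A=\frac12\gamma^{-1}\gamma'$ and $H=\tr A$. Then
\begin{equation}\label{eqFoliated}
 R(u^2ds^2+\gamma)=R_\gamma-\frac{2\Delta_\gamma u}{u}+\frac{2Hu'}{u^3}-\frac{2H'+H^2+\tr A^2}{u^2},
\end{equation}
and the spheres have mean curvature $H/u$. When $H>0$, prescribing the scalar curvature is a forward parabolic equation for $u$, as in Bartnik's work~\cite{Bartnik}.

We mostly consider metrics of the form
\begin{equation}\label{eqForm}
 g=(1+v)\,ds^2+r^2(\sigma+m).
\end{equation}
Let $t=\tr^\sigma m$, and let $\mathring m$ be the trace-free part of $m$. By~\eqref{eqFoliated}, $R_g+n(n-1)$ is the sum of
\begin{equation}\label{eqL}
\begin{split}
 L(v,m)={}&-r^{-n}(r^nt')'+r^{-2}\Big(\divg\divg\mathring m-\frac{n-2}{n-1}(\Delta+n-1)t\Big)\\
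 &+(n-1)(\coth s\;v'+nv)+r^{-2}\big((n-1)(n-2)-\Delta\big)v
\end{split}
\end{equation}
and of a remainder which is quadratic in $(v,m)$ and their first two derivatives. The operators in~\eqref{eqL} are those of $\sigma$.

Let $\Pi$ be the $L^2$-projection onto the affine functions on $\bS^{n-1}$. These have vanishing trace-free Hessian, so $\Pi\divg\divg\mathring m=0$. Conversely,
\begin{equation}\label{eqDivDiv}
 \divg\divg(\nabla^2w)^\circ=\frac{n-2}{n-1}\Delta(\Delta+n-1)w .
\end{equation}
Hence every function in $\ker\Pi$ is the double divergence of a trace-free tensor, which depends linearly and continuously on it in the $C^\infty$ topology.

\subsection{Ends and their mass}

Until the end of Subsection~\ref{subsecMatter}, the notation $O(r^{-a})$ includes the same bound on all derivatives with respect to $\partial_s$ and $\nabla^\sigma$.

\begin{definition}\label{defEnd}
An \emph{end} is a smooth metric of the form~\eqref{eqForm} on $\{s>s_0\}$ such that, for some $\tau>n/2$, $\delta>0$ and $v_\infty\in C^\infty(\bS^{n-1})$,
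\begin{gather*}
 m=O(r^{-\tau}),\qquad v=v_\infty r^{-n}+O(r^{-n-\delta}),\\
 0\leq R+n(n-1)=O(r^{-n-\delta}).
\end{gather*}
\end{definition}

Every vacuum metric of order $k>n/2$ in the sense of~\cite{CDG} is an end with $v=0$, once it has been made transverse by its adjustment diffeomorphism~\cite[Section~2]{CDG}. We may assume that $\tau<n$, that $\tau<n-2$ if $n\geq5$, and that $\delta<\min(2\tau-n,1)$. We decrease $\delta$ further when needed.

\begin{lemma}\label{lmTrace}
For every end there is a function $t_\infty\in C^\infty(\bS^{n-1})$ such that
\begin{itemize}
\item if $n=3,4$, then $t=t_\infty r^{-n}+O(r^{-n-\delta})$;
\item if $n\geq5$, then $t=O(r^{-\tau-2})$ and $\Pi t=t_\infty r^{-n}+O(r^{-n-\delta})$.
\end{itemize}
\end{lemma}

\begin{proof}
The quadratic remainder and the second line of~\eqref{eqL} are $O(r^{-n-\delta})$. Therefore
\[
 (r^nt')'=r^{n-2}\Big(\divg\divg\mathring m-\frac{n-2}{n-1}(\Delta+n-1)t\Big)+O(r^{-\delta}).
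\]
If $n\leq4$, then $\tau>n-2$ and the right-hand side is $O(r^{-\delta})$. So $r^nt'$ converges at this rate, and we integrate $t'$ from infinity.

If $n\geq5$, the same integration gives $t=O(r^{-\tau-2})$. Applying $\Pi$ removes $\mathring m$ from the equation. A bound $\Pi t=O(r^{-a})$ with $a<n-2$ then improves to $O(r^{-a-2})$. After finitely many steps $a>n-2$, and we conclude as for $n\leq 4$.
\end{proof}

We set
\[
 \mu=t_\infty+\frac{n-1}{n}v_\infty,\qquad p=\int_{\bS^{n-1}}(1,x)\,\mu\,d\sigma .
\]
For $n=3,4$, $\mu$ is the mass aspect function of~\cite{Wang,CGNP}. For $n\geq5$ only $\Pi\mu$ matters. In every dimension $p$ is a positive multiple of the mass vector of~\cite{CH}, since for metrics~\eqref{eqForm} the flux integrals defining that vector involve only $\Pi t$ and $\Pi v$.

\section{Gluing of ends}\label{secGluing}

\subsection{Gluing with matter}\label{subsecMatter}

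The idea of changing the mass aspect by a trace-free perturbation of order $r^{2-n}$ comes from~\cite{CGNP}. The square of such a perturbation is negligible for $n\geq5$, borderline for $n=4$, and too large for $n=3$.

\begin{proposition}\label{propMatter}
Let $g_1,g_2$ be as in Theorem~\ref{thmGluing}. There is $\Lambda\geq1$ such that, for all large $s_1$, there is a metric~\eqref{eqForm} which equals $g_1$ for $s\leq s_1$, equals $g_2$ for $s\geq s_1+3\Lambda$, and has $R>-n(n-1)$ in between. On $\{s\geq s_1\}$, $v$ and $m$ tend to zero in $C^2$ as $s_1\to\infty$.
\end{proposition}

\begin{proof}
Let $(v_i,m_i)$ represent $g_i$. A hat denotes the difference of a quantity for $g_2$ and for $g_1$. We first choose a smooth function $\nu>0$ with $\Pi\nu=\Pi\hat\mu$. If $n=3$ we take $\nu=\hat\mu$. If $n\geq4$ we take a multiple of $(1-a\cdot x)^{-n}$ with $|a|<1$. The moments of this function are proportional to $(1,a)$, so every future timelike vector is obtained.

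Let $\chi_0$ and $\chi$ be fixed non-decreasing smooth functions of $(s-s_1)/\Lambda$. In this variable, $\chi_0$ increases from $0$ to $1$ on $[0,3]$, with positive derivative inside, and $\chi$ increases from $0$ to $1$ on $[1,2]$. Using $e^{-1/z}$ as a model near the endpoints, we arrange that
\begin{equation}\label{eqCutoff}
 \chi_0\leq C\Lambda\chi_0'\ \text{ on }[0,1],\qquad
 1-\chi_0\leq C\Lambda\chi_0'\ \text{ on }[2,3].
\end{equation}
We define
\[
 v=v_1+\chi\hat v+w,\qquad m=m_1+\chi\hat m+k,
\]
where
\[
 w=\frac{r^{-n}}{n-1}\Big(n(\chi_0-\chi)\nu+\chi'\hat t_\infty\Big),
\]
and $k$ is a trace-free tensor, supported in the middle third of the shell, to be chosen below. All implied constants are independent of $\Lambda$ and $s_1$.

Consider first the middle third. By~\eqref{eqL},
\begin{align*}
 L(w,0)&=r^{-n}\big(n(\chi_0'-\chi')\nu+\chi''\hat t_\infty\big)+O(r^{-n-2}),\\
 [L,\chi](\hat v,\hat m)&=-\chi''\hat t-2\chi'\hat t'-\coth s\;\chi'\big(n\hat t-(n-1)\hat v\big).
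\end{align*}
Set $F=[L,\chi](\hat v,\hat m)+r^{-n}(\chi''\hat t_\infty-n\chi'\nu)$. This function is supported in the middle third, and
\begin{equation}\label{eqMiddle}
\begin{split}
 L(v,m)={}&(1-\chi)L(v_1,m_1)+\chi L(v_2,m_2)+n\chi_0'\nu r^{-n}\\
 &+F+r^{-2}\divg\divg k+O(r^{-n-\delta}).
\end{split}
\end{equation}
By Lemma~\ref{lmTrace}, we have $\Pi F=O(r^{-n-\delta})$ in every dimension, and
\[
 F=\begin{cases}
 n\chi'(\hat\mu-\nu)r^{-n}+O(r^{-n-\delta})&\text{if }n=3,4,\\
 O(r^{-\tau-2})&\text{if }n\geq5.
 \end{cases}
\]
If $n=3$, then $F=O(r^{-3-\delta})$ and we take $k=0$. If $n\geq4$, we use~\eqref{eqDivDiv} to solve $\divg\divg k=-r^2(1-\Pi)F$. Then $k=O(r^{-\tau})$ for $n\geq5$, while $k=O(\Lambda^{-1}r^{-2})+O(r^{-2-\delta})$ for $n=4$.

In all cases the second line of~\eqref{eqMiddle} is $O(r^{-n-\delta})$. The quadratic remainders of $g$, $g_1$ and $g_2$ are bounded by $C(\Lambda^{-2}+r^{-\delta})r^{-n}$. Since $\chi_0'\geq c/\Lambda$ on the middle third, we obtain there
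\[
 R_g+n(n-1)\geq\big(c\Lambda^{-1}-C\Lambda^{-2}-Cr^{-\delta}\big)r^{-n}.
\]
This is positive if we choose first $\Lambda$ and then $s_1$ large.

On the first third, $g=g_1+w\,ds^2$ with $w=\frac n{n-1}\chi_0\nu r^{-n}$. Along the segment from $g_1$ to $g$, the linearization of~\eqref{eqFoliated} with respect to the coefficient of $ds^2$ is $L(\cdot,0)$, up to terms with coefficients $O(r^{-\delta})$. Hence
\[
 R_g-R_{g_1}\geq r^{-n}\big(n\chi_0'\nu-Cr^{-\delta}(\chi_0+\chi_0')\big).
\]
By~\eqref{eqCutoff}, this is positive for $s>s_1$ when $s_1$ is large. The last third is treated in the same way, with $g_2$ and $\chi_0-1$ in place of $g_1$ and $\chi_0$.
\end{proof}

\subsection{Removing the matter}

That oscillations lower the scalar curvature is the principle behind Lohkamp's theorem~\cite{Lohkamp}; see~\cite{Flex} for a recent local result of this kind. They also supply the missing energy in~\cite{CR,MOT}. We need an exact version which keeps the mean convex foliation. We will use the following local deformation theorem, in which $L_g$ is the linearized scalar curvature at $g$.

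\begin{theorem}[{\cite{Corvino}, \cite[Theorem~2]{CS}, \cite{CD03}}]\label{thmCorvino}
Let $g$ be a smooth metric on a compact connected domain $\overline\Omega$ with smooth boundary, and let $\cN=\ker L_g^*$, a finite-dimensional space. Fix a compact set $K\subset\Omega$ and a non-zero function $0\leq\xi\in C_c^\infty(\Omega)$. There is an integer $l$ such that the following holds. If $\tilde g$ and $e$ are smooth, $e$ is supported in $K$, and $\tilde g-g$ and $e$ are small in $C^l$, then there is a smooth symmetric tensor $k$, vanishing to infinite order on $\partial\Omega$, with
\[
 R_{\tilde g+k}-R_{\tilde g}-e\in\xi\cN,\qquad \|k\|_{C^2}\leq C\|e\|_{C^l}.
\]
It depends continuously on $(\tilde g,e)$.
\end{theorem}

\begin{proposition}\label{propVacuum}
Let $g=u^2ds^2+\gamma$ be a metric on $[a_0,b_0]\times\bS^{n-1}$, $n\geq3$, with $H>0$. Suppose that $f=R_g+n(n-1)$ is positive for $a_1<s<b_1$ and zero elsewhere, where $a_0<a_1<b_1<b_0$. Then $g$ is a uniform limit of vacuum metrics which agree with $g$ near the boundary and for which the spheres are strictly mean convex.
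\end{proposition}

\begin{proof}
Fix $b_1<b_2<b_3<b_0$. Let $\Omega=(b_2,b_3)\times\bS^{n-1}$, and let $\cN=\ker L_g^*$ on $\Omega$.

\emph{Step 1: parameters.} For small $\zeta\in C_c^\infty((a_1,b_1)\times\bS^{n-1})$, let $w_\zeta$ solve the parabolic problem
\begin{equation}\label{eqAveraged}
 R(w^2ds^2+\gamma)+n(n-1)=\frac{u^2f+\zeta}{w^2},\qquad w=u\ \text{ at }s=a_0.
\end{equation}
For $\zeta$ in a finite-dimensional space, $w_\zeta=u+z_\zeta+O(\|\zeta\|^2)$, where $z_\zeta$ solves the linearized problem with source $\zeta/u^2$.

The restrictions of the functions $z_\zeta$ to $\{s=b_2\}$ are dense in $L^2$. Indeed, a function orthogonal to all of them is the final value of a solution of the adjoint equation which vanishes for $a_1<s<b_1$. By backward uniqueness it is zero.

Next, a non-zero $V\in\cN$ cannot vanish identically on $\{s=b_2\}$. The equation $L_g^*V=0$ makes $\nabla^2V$ a multiple of $V$. If $V$ vanished on this sphere, then so would $\nabla^2V$, and $H>0$ would give $dV=0$ there. Integrating along geodesics would then give $V=0$.

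We can therefore choose a finite-dimensional space $\mathcal Z$ of functions $\zeta$ on which
\[
 \mathcal T\colon\mathcal Z\to\cN^*,\qquad
 \mathcal T\zeta(V)=-\int_{\{s=b_2\}}\frac{2H}{u^2}\,z_\zeta V\,d\mu^\gamma ,
\]
is an isomorphism. From now on $\zeta\in\mathcal Z$ and $\|\zeta\|\leq\epsilon$, with $\epsilon$ small.

\emph{Step 2: oscillations.} Since $n-1\geq2$, there are trace-free, $\gamma$-self-adjoint endomorphism fields $B_1,\dots,B_J$ with $\sum\tr B_j^2=8$. Let $\eta_0(s)$ be a cut-off function with compact support in $(a_1,b_1)$, and set $\alpha=\eta_0(u^2f+\zeta)^{1/2}$, a smooth function. As $f$ vanishes to infinite order at $a_1$ and $b_1$, we can make $\alpha^2$ as close as we wish to $u^2f+\zeta$ in any $C^l$ norm. For large $\lambda$, let
\[
 \gamma^\lambda=\gamma\exp\Big(\alpha\sum_j\frac{\sin(j\lambda s)}{j\lambda}B_j\Big).
\]
This family has the same volume form as $\gamma$, hence the same $H$. In the norms $C^0([a_0,b_0],C^l(\bS^{n-1}))$ we have $\gamma^\lambda=\gamma+O(\lambda^{-1})$ and
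\[
 A^\lambda=A+\frac\alpha2\sum_j\cos(j\lambda s)B_j+O(\lambda^{-1}).
\]
Thus
\[
 \tr(A^\lambda)^2=\tr A^2+\alpha^2+\omega(s,x,\lambda s)+O(\lambda^{-1}),
\]
where $\omega$ is smooth, vanishes where $\alpha$ does, and is periodic with mean zero in its last variable.

By~\eqref{eqFoliated}, the metric $w^2ds^2+\gamma^\lambda$ is vacuum exactly when
\begin{equation}\label{eqParabolic}
 2Hw'=2w^2\Delta_{\gamma^\lambda}w+\big(2H'+H^2+\tr(A^\lambda)^2\big)w-\big(R_{\gamma^\lambda}+n(n-1)\big)w^3 .
\end{equation}
Let $\bar w$ solve~\eqref{eqAveraged} with $\alpha^2$ in place of $u^2f+\zeta$. Let $w_1$ be the primitive of $\bar w\omega/(2H)$ in the last variable which has mean zero. Then $\bar w+\lambda^{-1}w_1(s,x,\lambda s)$ solves~\eqref{eqParabolic} up to $O(\lambda^{-1})$ in the above norms. The coefficients of~\eqref{eqParabolic} are bounded in these norms, uniformly in $\lambda$. Energy estimates for the difference therefore show that the solution $w$ with $w=u$ at $s=a_0$ exists on $[a_0,b_0]$, and that $w=\bar w+O(\lambda^{-1})$. For $s\geq b_1$ the equation does not involve $\lambda$, so there the estimate extends to all $s$-derivatives.

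We have obtained vacuum metrics $w^2ds^2+\gamma^\lambda$, depending continuously on $\zeta$, which equal $g$ for $s\leq a_1$. By choosing first $\eta_0$ and then $\lambda$, we make $w-w_\zeta$ arbitrarily small, uniformly in $\zeta$, both in $C^0$ and in $C^{l+2}(\overline\Omega)$.

\emph{Step 3: matching.} Let $\eta(s)$ be a cut-off function passing from $1$ to $0$ strictly inside $(b_2,b_3)$. Set $z=w-u$ and
\[
 \tilde g=(u+\eta z)^2ds^2+\gamma^\lambda .
\]
This metric is vacuum outside a fixed compact subset of $\Omega$, and it equals $g$ for $s\geq b_3$. Theorem~\ref{thmCorvino} gives $k$ with $R_{\tilde g+k}+n(n-1)\in\xi\cN$. This function vanishes if and only if the linear form
\[
 \mathcal O(\zeta)\colon V\mapsto\int_\Omega V\big(R_{\tilde g+k}+n(n-1)\big)\,d\mu^g
\]
vanishes on $\cN$.

We expand about $g$ and integrate by parts, using $L_g^*V=0$. The linear term in $k$ drops out. By~\eqref{eqFoliated}, the linear term in $\eta z$ leaves only the boundary integral $-\int_{\{s=b_2\}}2Hu^{-2}zV\,d\mu^\gamma$. Hence
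\[
 \mathcal O(\zeta)=\mathcal T\zeta+O(\epsilon^2)+o(1),
\]
where $o(1)$ is the error from Step~2. For small $\epsilon$, and a small enough error, Brouwer's theorem gives a zero of $\mathcal O$ with $\|\zeta\|\leq\epsilon$. The corresponding metric $\tilde g+k$ is vacuum. Outside $\Omega$ its spheres have mean curvature $H/w$ or $H/u$, and in $\Omega$ it is $C^2$-close to $g$. Letting $\epsilon\to0$ gives the uniform approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmGluing}]
Apply Proposition~\ref{propMatter}. If both ends are vacuum, apply Proposition~\ref{propVacuum} to the result on a slightly larger shell. This leaves the metric unchanged for $s\leq s_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmHigh}]
Necessity is the positive mass theorem~\cite[Theorem~4.1]{CH}. For sufficiency, apply Theorem~\ref{thmGluing} with $g_1=b$ and $g_2=g$. All coordinate spheres of the resulting metric on $\bR^n$ are strictly mean convex. By the maximum principle there is no closed minimal hypersurface.
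\end{proof}

\section{Filling three-dimensional ends}\label{secFilling}

From now on $n=3$. By Theorem~\ref{thmGluing}, to fill an end with mass aspect $\mu$ it is enough to find a complete vacuum metric on $\bR^3$ whose mass aspect is smaller than $\mu$. We look for it in a convex family, so that the pointwise inequality can be tested against one measure at a time. The use of solutions of $\Delta V=3V$ as test functions for the mass aspect follows Gicquaud and Sakovich~\cite{GS}.

\subsection{A convex family of supersolutions}

In this section operators refer to $b$, and $|h|_2^2=|h|^2+|\nabla h|^2+|\nabla^2h|^2$. The linearized scalar curvature is $Lh=\divg\divg h-\Delta\tr h+2\tr h$. The function $V=V_N$ of~\eqref{eqPoisson} satisfies
\[
 S\coloneqq L^*V=\nabla^2V-Vb,\qquad |\nabla V|\leq3V,\qquad|S|\leq CV .
\]
The bounds hold for the kernel in~\eqref{eqPoisson}, hence for $V$. Let $I_\ell(N)$ be the integral of $|S|^2/V$ over $\{s\leq\ell\}$.

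Let $G=(3-\Delta)^{-1}$. Its kernel is $e^{-2d}/(4\pi\sinh d)$, where $d$ is the distance. If $f\in C_c^\infty(\bH^3)$, then $u=Gf$ is $O(r^{-3})$. We write $\mu[u]=\frac{32}3\lim r^3u$, which is the mass aspect of $(1+u)^4b$. The formula for the kernel gives
\begin{equation}\label{eqPairing}
 \int_{\bS^2}\mu[u]\,dN=\frac83\int_{\bH^3}V_Nf\,d\mu^b .
\end{equation}

Let $\phi=1+u$. Since $\phi^5-\phi\geq4u$, there are universal constants $\epsilon_0,C_0>0$ such that, whenever $|h|_2,|u|_2\leq\epsilon_0$,
\begin{equation}\label{eqSuper}
 -8\Delta_{b+h}\phi+R_{b+h}\phi+6\phi^5\geq8(3-\Delta)u+Lh-C_0\big(|h|_2^2+|u|_2^2\big).
\end{equation}
Outside the support of $h$ the last term can be omitted.

For $\ell\geq1$, fix a cut-off function $0\leq\zeta\leq1$ with compact support, equal to $1$ on $\{s\leq\ell+3\}$, with $|\nabla\zeta|\leq1$. Let $\cK_\ell$ be the set of pairs $(h,u)$ such that $h$ is smooth and supported in $\{s\leq\ell+3\}$, $u=Gf$ with $f\in C_c^\infty(\bH^3)$, $|h|_2,|u|_2\leq\epsilon_0$, and
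\begin{equation}\label{eqConvex}
 8f+Lh\geq C_0\zeta\big(|h|_2^2+|u|_2^2\big).
\end{equation}
The set $\cK_\ell$ is convex, and it contains $(0,0)$.

\begin{lemma}\label{lmYamabe}
If $(h,u)\in\cK_\ell$, there is a complete vacuum metric on $\bR^3$ whose end has mass aspect at most $\mu[u]$.
\end{lemma}

\begin{proof}
By~\cite{ACF}, there is a function $\phi_*>0$, tending to $1$ at infinity, such that $\phi_*^4(b+h)$ is vacuum. Since $b+h=b$ near infinity, $\phi_*=1+O(r^{-3})$ is smooth up to the conformal boundary. So this metric has an end in the sense of Definition~\ref{defEnd}, with mass aspect $\frac{32}3\lim r^3(\phi_*-1)$. By~\eqref{eqSuper} and~\eqref{eqConvex}, $1+u$ is a supersolution of the equation satisfied by $\phi_*$. The maximum principle, applied to $(1+u)/\phi_*$, gives $\phi_*\leq1+u$.
\end{proof}

\begin{lemma}\label{lmGain}
There is a universal constant $c>0$ such that, for every $\ell$ and every $N$, some $(h,u)\in\cK_\ell$ satisfies
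\[
 \int\mu[u]\,dN\leq-c\,I_\ell(N).
\]
\end{lemma}

\begin{proof}
All constants below are independent of $\ell$ and $N$. Let $\{x_i\}$ be a maximal $1$-separated subset of $\{s\leq\ell\}$, and let $B_i$ be the unit ball about $x_i$. The tensor $S$ is trace-free and satisfies the Codazzi equation, so it solves an elliptic system. By interior estimates, $\|S\|_{L^2(B_i)}$ is bounded by any negative norm of $S$ on $2B_i$. We can therefore choose $h_i\in C_c^\infty(2B_i)$ with
\[
 \|h_i\|_{C^3}\leq1,\qquad\int\langle S,h_i\rangle\geq c'\|S\|_{L^2(B_i)} .
\]
Set
\[
 a_i=\frac{\|S\|_{L^2(B_i)}}{V(x_i)},\qquad h=\epsilon\sum a_ih_i,\qquad\Theta=\sum a_i^2V(x_i).
\]
The numbers $a_i$ are bounded, the balls $2B_i$ have bounded overlap, and $V$ is comparable to $V(x_i)$ on $2B_i$. Hence $I_\ell(N)\leq C\Theta$, and
\begin{equation}\label{eqh}
 \|h\|_{C^3}\leq C\epsilon,\qquad\int\langle S,h\rangle\geq c'\epsilon\Theta,\qquad\int V|h|_2^2\leq C\epsilon^2\Theta .
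\end{equation}

The operator $G$ is bounded from $C^{0,1/2}$ to $C^{2,1/2}$. For small $\epsilon$, the contraction principle gives $u=Gf$ with equality in~\eqref{eqConvex} and $\|u\|_{C^{2,1/2}}\leq C\epsilon$. By elliptic regularity $u$ is smooth, and $f$ has compact support. So $(h,u)\in\cK_\ell$.

Since $\Delta V=3V$, integration by parts gives
\[
 \int Vuf=\int V\Big(|\nabla u|^2+\frac32u^2\Big).
\]
There is no boundary term, because $u=O(r^{-3})$ and the mean of $V$ on spheres is $O(r)$. Together with local elliptic estimates, this yields
\[
 \int V|u|_2^2\leq C\int Vf^2\leq C\int V|h|_2^2+C\epsilon^2\int V|u|_2^2 .
\]
For small $\epsilon$ we absorb the last term and get $\int V|u|_2^2\leq C\epsilon^2\Theta$. Finally, by~\eqref{eqPairing} and~\eqref{eqh},
\[
 3\int\mu[u]\,dN=-\int\langle S,h\rangle+C_0\int\zeta V\big(|h|_2^2+|u|_2^2\big)\leq(-c'\epsilon+C\epsilon^2)\Theta .
\]
It remains to fix a small $\epsilon$.
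\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmThree}\,(2)]
Let $c$ be as in Lemma~\ref{lmGain}. The functions $N\mapsto\int\mu\,dN+cI_\ell(N)$ are continuous on the weakly compact set of probability measures. They increase with $\ell$, and their limit is positive by assumption. So one of them is positive everywhere, and we fix the corresponding $\ell$.

Consider the open convex subset of $C^0(\bS^2)$ given by
\[
 \mathcal C=\{\mu[u]+\nu\mid(h,u)\in\cK_\ell,\ \nu>0\}.
\]
Suppose that $\mu\notin\mathcal C$. By the Hahn--Banach theorem, there is a non-zero measure $N$ whose value on $\mu$ is at most its value on any element of $\mathcal C$. Since $\nu>0$ is arbitrary, $N$ is positive, and we normalize it. Lemma~\ref{lmGain} then gives $\int\mu\,dN\leq-cI_\ell(N)$, a contradiction.

Hence $\mu>\mu[u]$ for some $(h,u)\in\cK_\ell$. Theorem~\ref{thmGluing} attaches the given end to the metric of Lemma~\ref{lmYamabe}.
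\end{proof}

\subsection{A Sobolev criterion}

\begin{proof}[Proof of Theorem~\ref{thmThree}\,(3)]
Let $N$ be a smooth positive function with $\int N\,d\sigma=1$ and $I=I(N)<\infty$. In the ball model $b=\rho^{-2}\delta$, where $\rho=1/(1+\cosh s)$. The function $W=\rho V_N$ is continuous on the closed ball, with boundary value $N$. Since $V_1=\cosh s$, we have $W\leq\max N$. By the conformal covariance of the trace-free Hessian,
\[
 I=\int_{B_1(0)}\frac{|(\partial^2W)^\circ|^2}{W}\,dx .
\]

We have $\partial\Delta W=\frac32\divg(\partial^2W)^\circ$ for the Euclidean operators. By Ne\v{c}as' inequality, $\Delta W$ minus a constant is bounded in $L^2$ by $\|(\partial^2W)^\circ\|_{L^2}$. So this norm bounds the $H^2$-distance from $W$ to the span of $1$, $x^i$ and $|x|^2$. These functions are affine on $\bS^2$. With $X=\|(1-\Pi)N\|_{H^{3/2}}$, the trace theorem and the embedding $H^{3/2}(\bS^2)\subset C^0$ give
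\[
 X^2\leq CI\max N\leq CI(1+X).
\]
Thus $X\leq C(\sqrt I+I)$, and
\begin{equation}\label{eqDual}
 \Big|\int\mu'\,dN\Big|\leq C\|\mu'\|_{H^{-3/2}}\big(\sqrt{I(N)}+I(N)\big).
\end{equation}

Any probability measure is a weak limit of smooth positive averages of its rotations, and by convexity such averaging does not increase $I$. So~\eqref{eqDual} holds for all probability measures. If $I(N)<\infty$ and $C\|\mu'\|_{H^{-3/2}}\leq c/2$, it gives
\[
 \int\mu\,dN+cI(N)\geq\bar\mu-\frac{C^2}{2c}\|\mu'\|_{H^{-3/2}}^2 .
\]
The right-hand side is positive when $\|\mu'\|_{H^{-3/2}}$ is at most a small enough multiple of $\sqrt{\bar\mu}$. This proves (3) with a smaller constant. Decreasing $c$ in (2) is harmless: the same estimate applies to the smaller constant, so we may keep the constant of Lemma~\ref{lmGain} in (2) and use the smaller one in the bound on $\mu'$. Thus in Theorem~\ref{thmThree} the letter $c$ stands for a universal constant in each of (2) and (3) separately.
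\end{proof}

\section{Obstructions in dimension three}\label{secObstruction}

We now prove Theorem~\ref{thmThree}\,(1). Witten's argument~\cite{Witten,AD,Wang,CH} controls only the affine moments of $\mu$. To reach the others, we use two harmonic spinors to map the filling to the closed unit ball, and we pull back the test function by this map.

\subsection{Harmonic spinors}

By~\eqref{eqL}, the metric
\begin{equation}\label{eqModel}
 u^2ds^2+r^2\sigma,\qquad u^2=1+\tfrac32\mu r^{-3}-r^{-4},
\end{equation}
has $R+6=2r^{-4}+O(r^{-5})$. It is therefore an end with mass aspect $\mu$. If some end with mass aspect $\mu$ has a filling, then by Theorem~\ref{thmGluing} so does~\eqref{eqModel} with $\mu+\epsilon$ in place of $\mu$. We can let $\epsilon\to0$ in the final estimate, so we may assume that $(M,g)$ is a filling of~\eqref{eqModel}.

We use Hermitian Clifford multiplication. In an oriented orthonormal frame it satisfies $\gamma_i\gamma_j=\delta_{ij}+\mathrm i\,\varepsilon_{ijk}\gamma_k$. Set
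\[
 D=\gamma_i\nabla_i,\qquad\hnabla_i=\nabla_i-\tfrac12\gamma_i .
\]
Then $D^2=\Delta-R/4$ and $\gamma_i\hnabla_i=D-\frac32$. We regard a pair of spinors as a linear map from $\bC^2$ to the spinor bundle. On $\bH^3$ there is a $\hnabla$-parallel pair $\kappa$ with
\[
 \kappa^*\kappa=\cosh s+\sinh s\;x^jP_j,
\]
where the $P_j$ are the Pauli matrices. On the end we identify the spinors of $g$ and $b$ by matching the unit normals $e_3$ of the spheres.

\begin{lemma}\label{lmSpinor}
There is a pair $\Psi$ on $M$ with $\gamma_i\hnabla_i\Psi=0$ such that, on the end, $\Psi=\kappa+\xi$ with $|\xi|+|\nabla\xi|=O(r^{-2})$. In particular, $|\hnabla\Psi|=O(r^{-2})$.
\end{lemma}

\begin{proof}
We extend $\kappa$ to $M$ using a cut-off function. Then $\hnabla\kappa$ and its derivatives are $O(r^{-5/2})$, so they lie in $L^2$. As $M$ is complete, $D$ is skew-adjoint, and $D-\frac32$ is invertible on $L^2$. Let $\xi\in L^2$ solve $(D-\frac32)\xi=-(D-\frac32)\kappa$. By elliptic estimates $\xi$ tends to zero at infinity.

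Applying $D+\frac32$, and using Kato's inequality and $R\geq-6$, we find
\[
 \Delta|\xi|\geq\tfrac34|\xi|-Cr^{-5/2}.
\]
Since $\Delta r^{-2}=o(r^{-2})$, a large multiple of $r^{-2}$ is a barrier near infinity. Elliptic estimates then bound $\nabla\xi$.
\end{proof}

We introduce the matrix-valued function and vector fields
\[
 \cV=\Psi^*\Psi,\qquad J_i=\Psi^*\gamma_i\Psi,\qquad Z_i=\Psi^*\hnabla_i\Psi,
\]
and write $2Z=X-\mathrm iK$ with $X$ and $K$ Hermitian. The Dirac equation implies $\varepsilon_{kij}\gamma_j\hnabla_i\Psi=\mathrm i\hnabla_k\Psi$. From this and the Lichnerowicz formula, we obtain
\begin{equation}\label{eqIdentities}
\begin{gathered}
 \nabla\cV=J+X,\qquad\divg J=3\cV,\qquad\curl J=K=-\curl X,\\
 \divg X=2(\hnabla_i\Psi)^*\hnabla_i\Psi+\tfrac12(R+6)\cV .
\end{gathered}
\end{equation}
We expand each matrix as $A=A^0+A^jP_j$, and set $V=\cV^0$ and $\Gamma=|\hnabla\Psi|^2$. Since $\divg X$ is positive semi-definite,
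\begin{equation}\label{eqPositive}
 |\divg X^j|\leq\divg X^0,\qquad\Gamma\leq\divg X^0 .
\end{equation}

\begin{lemma}\label{lmFlux}
Let $T$ be a smooth function on $\bS^2$ with values in the Hermitian matrices. The flux of $\tr(TX)$ through the coordinate spheres tends to
\[
 \frac32\int_{\bS^2}\mu\,\tr\big(T(1+x^jP_j)\big)\,d\sigma .
\]
In particular, $\int_M\divg X^0=\frac32E$, and so $E\geq 0$.
\end{lemma}

\begin{proof}
By the Dirac equation, $\hnabla_3\Psi=\cA\Psi$, where
\[
 \cA=-\gamma_3\sum_{A=1}^2\gamma_A\hnabla_A=\mathcal D-u^{-1}\coth s+\gamma_3 .
\]
Here $\mathcal D$ is the self-adjoint Dirac operator of the round sphere of radius $r$. Thus $\cA=\cA_b+(1-u^{-1})\coth s$, where $\cA_b$ is the corresponding operator for $b$, and $\cA_b\kappa=0$. The flux equals
\[
 2\int(1-u^{-1})\coth s\,\tr(T\cV)+2\operatorname{Re}\int\langle\Psi T,\cA_b\xi\rangle .
\]
The first term has the stated limit. The spheres have area $O(r^2)$, so in the second term we may replace $\Psi$ by $\kappa$. We then move $\cA_b$ to the other side. As $\cA_b(\kappa T)=O(r^{-1/2})$ and $\xi=O(r^{-2})$, this term tends to zero.
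\end{proof}

\subsection{The map to the ball}

Where $\Psi\neq0$, we define
\begin{gather*}
 y^j=\cV^j/V,\qquad q=1-|y|^2\in[0,1],\\
 \vartheta^j=(J^j-y^jJ^0)/V,\qquad\Xi^j=X^j-y^jX^0 .
\end{gather*}
Then $\nabla y=\vartheta+\Xi/V$. On $\bH^3$, $y$ is the Klein model. On the end of $M$, Lemma~\ref{lmSpinor} gives $y=x+O(r^{-2})$ and $V^2q=\det\cV\to1$. Below, $\lesssim$ denotes an inequality with a universal constant. We clearly have $|J|\lesssim V$ and $|X|+|K|\lesssim\sqrt{V\Gamma}$.

\begin{lemma}\label{lmAlgebra}
We have
\begin{gather}
 |\vartheta|\lesssim\sqrt q,\qquad
 |\Xi^j-\varepsilon_{jlm}y^lK^m|\lesssim\sqrt{qV\Gamma},\label{eqGood}\\
 |\curl\vartheta|\lesssim\sqrt{\Gamma/V},\qquad
 \langle\vartheta^j,J^0\rangle=Vq\,y^j .\label{eqTheta}
\end{gather}
\end{lemma}

\begin{proof}
Let $Q=1-y^jP_j$. Then $Q\cV=Vq$, so $|\Psi Q|^2=2Vq$. It follows that
\[
 |QJ|\lesssim V\sqrt q,\qquad|QZ|\lesssim\sqrt{qV\Gamma}.
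\]
For any matrix $A$, the coefficient of $P_j$ in $QA$ is $A^j-y^jA^0-\mathrm i\,\varepsilon_{jlm}y^lA^m$. Taking real parts for $A=J$ and for $A=2Z$ gives~\eqref{eqGood}.

Next we take the curl of $V\vartheta^j=J^j-y^jJ^0$ and use~\eqref{eqIdentities}. The terms $J^0\times\vartheta^j$ on the two sides cancel, leaving
\[
 V\curl\vartheta^j=K^j-y^jK^0-X^0\times\vartheta^j-V^{-1}\Xi^j\times J^0 .
\]
This is bounded by a multiple of $\sqrt{V\Gamma}$.

Finally, the Fierz identity for the $\gamma_i$ reads
\[
 \sum_i\tr(AJ_i)\tr(BJ_i)=2\tr(A\cV B\cV)-\tr(A\cV)\tr(B\cV).
\]
It gives $|J^0|^2=V^2|y|^2$ and $\langle J^0,J^j\rangle=V^2y^j$, and the last formula follows.
\end{proof}

We will apply the divergence theorem to vector fields which are a product of $J$ or $X$ with a $C^1$ function of $\Psi/|\Psi|$. Such a field is locally $O(|\Psi|)$ and has a locally bounded derivative where $\Psi\neq0$. Extended by zero, it is locally Lipschitz, and its divergence vanishes almost everywhere on $\{\Psi=0\}$. So the zeros of $\Psi$ can be ignored.

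The next lemma replaces a volume bound, which is not available on an arbitrary filling.

\begin{lemma}\label{lmVolume}
We have $\int_MVq^2\lesssim1+E$.
\end{lemma}

\begin{proof}
Let $a(q)=2q^{3/2}-q^2$, and let $\dot a$ be its derivative. By~\eqref{eqIdentities} and~\eqref{eqTheta},
\[
 \divg\big(a(q)J^0\big)=V\big(3a-2q(1-q)\dot a\big)-\frac{2\dot a}{V}\langle y^j\Xi^j,J^0\rangle .
\]
The first bracket equals $q^2+6q^{5/2}-4q^3$, which is at least $q^2$. By~\eqref{eqGood}, $|y^j\Xi^j|\lesssim\sqrt{qV\Gamma}$, and $|\dot a|\lesssim\sqrt q$. Hence
\[
 \divg\big(a(q)J^0\big)\geq Vq^2-Cq\sqrt{V\Gamma}\geq\tfrac12Vq^2-C'\Gamma .
\]
At infinity $|a(q)J^0|\leq2q^{3/2}V\sim2r^{-2}$, so the limiting flux is at most $8\pi$. We conclude using~\eqref{eqPositive} and Lemma~\ref{lmFlux}.
\end{proof}

\subsection{The moment inequality}

\begin{proof}[Proof of Theorem~\ref{thmThree}\,(1)]
We may assume that $\|\varphi\|_{C^3}=1$. Extend $\varphi$ to a smooth function $W$ on the closed unit ball with $\|W\|_{C^3}\lesssim1$. We denote its derivatives by subscripts and evaluate them at $y$. Set
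\[
 F=(W-y^jW_j)X^0+W_jX^j,\qquad\beta_m=\varepsilon_{jlm}W_{jk}\,y^l\vartheta^k ,
\]
and consider the vector field $Y=F-\beta_m\times X^m$.

We first compute its flux at infinity. There $X=O(r^{-3/2})$ and $\beta=O(r^{-1})$, so the term $\beta_m\times X^m$ does not contribute. Since $y-x=O(r^{-2})$, we may replace $y$ by $x$ in $F$. By Lemma~\ref{lmFlux}, the flux of $Y$ tends to $\frac32\int\varphi\mu\,d\sigma$.

Next we estimate its divergence. We have
\[
 \divg F=(W-y^jW_j)\divg X^0+W_j\divg X^j+W_{jk}\langle\vartheta^k+\Xi^k/V,\Xi^j\rangle .
\]
By~\eqref{eqPositive}, \eqref{eqGood} and $|\Xi|^2/V\lesssim\Gamma$, this gives
\[
 \big|\divg F-\langle\beta_m,K^m\rangle\big|\lesssim\divg X^0+q\sqrt{V\Gamma}.
\]
On the other hand, $\curl X=-K$ implies
\[
 \divg(\beta_m\times X^m)=\langle\beta_m,K^m\rangle+\langle\curl\beta_m,X^m\rangle .
\]
By Lemma~\ref{lmAlgebra},
\[
 |\curl\beta|\lesssim|\nabla y||\vartheta|+|\curl\vartheta|\lesssim q+\sqrt{\Gamma/V}.
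\]
Altogether, $|\divg Y|\lesssim\divg X^0+q\sqrt{V\Gamma}$. Integrating, and using Lemmas~\ref{lmFlux} and~\ref{lmVolume}, we obtain
\[
 \Big|\int\varphi\mu\,d\sigma\Big|\lesssim E+\Big(\int_MVq^2\Big)^{1/2}\Big(\int_M\Gamma\Big)^{1/2}\lesssim E+\sqrt E .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corThree}]
The existence of a filling for $\bar\mu\geq c_2\epsilon^2$ follows from parts (2) and (3) of Theorem~\ref{thmThree}. Non-existence for $\bar\mu\leq c_1\epsilon^2$ follows from part (1) with $\varphi=\mu_1$. For $\bar\mu=c_1\epsilon^2/2$, the mass vector is future timelike and the inequality in (1) fails. Both properties persist under small perturbations of $\mu$. So it remains to see that the mass aspects of vacuum ends are dense in $C^\infty(\bS^2)$.

Consider $u^2ds^2+r^2\sigma$ with $u^{-2}=1-w/(r+r^3)$. By~\eqref{eqFoliated}, this metric is vacuum exactly when
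\[
 w'=\cosh s\;u^{-1}\Delta_\sigma u .
\]
This is a parabolic equation for $w$ whose coefficients are $O(r^{-2})$, hence integrable in $s$. Prescribe $w=w_0$ at a large value $s=s_1$. By the maximum principle and energy estimates, the solution exists for all $s\geq s_1$, and $w=w_\infty+O(r^{-2})$ with all derivatives. Moreover, $w_\infty\to w_0$ in $C^\infty$ as $s_1\to\infty$. The resulting vacuum end has mass aspect $\frac23w_\infty$.
\end{proof}

\end{document}
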